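\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{sthm}{Theorem}
\newtheorem{scor}[sthm]{Corollary}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{qu}{Question}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\ba}{{\mathbb A}}
\newcommand{\bc}{{\mathbb C}}
\newcommand{\bq}{{\mathbb Q}}
\newcommand{\br}{{\mathbb R}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fP}{{\mathfrak P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title[Small representations of Picard modular groups]
{Small unitary representations of Picard modular groups are abelian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a congruence subgroup, of any level, of a Picard modular group in $SU(n,1)$, $n\geq4$. We prove that a unitary representation of $\Gamma$ which maps the generators within $\epsilon$ of the identity has abelian image, where $\epsilon$ does not depend on the dimension of the representation. The same holds in certain towers of cocompact lattices. For Picard modular groups we also treat arbitrary algebraic targets, under a condition at the cusps. This is the opposite of the flexibility of surface groups found by Kim and Pansu.

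\medskip\noindent\textsc{R\'esum\'e}. Une repr\'esentation unitaire d'un groupe modulaire de Picard de congruence dans $SU(n,1)$, $n\geq4$, assez proche de l'identit\'e sur les g\'en\'erateurs, est ab\'elienne. La borne ne d\'epend pas de la dimension de la repr\'esentation.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a lattice in $SU(n,1)$ and $G$ a real algebraic group. This paper is about homomorphisms $\Gamma\to G$ which cannot be made Zariski dense by a small perturbation.

\begin{Def}
A homomorphism $\phi:\Gamma\to G$ is \emph{rigid} if some neighborhood of $\phi$ in $Hom(\Gamma,G)$ contains no homomorphism with Zariski dense image.
\end{Def}

For surface groups of large genus, this agrees with the terminology of I.~Kim and P.~Pansu, \cite{KP}.

\begin{qu}
\label{question}
Which homomorphisms of a complex hyperbolic lattice are rigid? Is the trivial homomorphism rigid?
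\end{qu}

\subsection{Earlier work}

\subsubsection{Surface groups}
For $n=1$, rigidity is rare. Kim and Pansu show that, in large genus, it only occurs in the presence of a maximal representation, \cite{KP}. In particular it never occurs for the trivial homomorphism to a connected reductive group, nor for a connected compact target.

\subsubsection{Higher dimensions}
For $n\geq2$, W.~Goldman and J.~Millson proved that a cocompact lattice of $SU(n,1)\subset SU(m,1)$ can only be deformed by conjugation and by homomorphisms to the centralizer $Z$ of $SU(n,1)$, \cite{GM}. Many other embeddings were treated by Kim, B.~Klingler and Pansu, \cite{KKP}, and by Klingler, \cite{Kl}. These theorems reduce the deformation problem to the study of $Hom(\Gamma,Z)$ near the trivial homomorphism, and say nothing about the latter space.

That space is not a point in general. By D.~Kazhdan, \cite{Ka}, and G.~Shimura, \cite{Sh}, the congruence lattices defined by a Hermitian form have unbounded first Betti numbers. Moreover, in dimensions $2$ and $3$ some lattices virtually surject onto surface groups (see \cite{De}), and these inherit flexibility.

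\subsubsection{Cup-products}
Deformations of the trivial homomorphism are governed by the cup-product $\Lambda^2H^1(\Gamma,\br)\to H^2(\Gamma,\br)$. For congruence lattices, its image has been studied by L.~Clozel, \cite{Cl}, by N.~Bergeron, J.~Millson and C.~Moeglin, \cite{BMM}, and by M.~Stover and D.~Toledo, \cite{ST}. Question \ref{question} requires information on its kernel.

\subsection{New rigidity results}

Let $E$ be a CM field with maximal totally real subfield $F$. Let $V$ be a Hermitian space over $E$ of dimension $N=n+1$, of signature $(n,1)$ at an embedding $\sigma_0:E\to\bc$ and positive definite at the other real places of $F$. A \emph{congruence lattice} is a group $\Gamma=SU(V)(F)\cap K$, where $K$ is a compact open subgroup of $SU(V)(\ba_f)$ and $\ba$ is the ring of adeles of $F$. \textbf{Throughout, $n\geq4$.}

Holomorphic $1$-forms on the corresponding ball quotient are sums of theta series, and each theta series has a CM type. We say that $\Gamma$ is \emph{pure} if at most one CM type occurs (Definition \ref{defpure}).

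\begin{ex}
\label{expure}
The following congruence lattices are pure.
\begin{enumerate}
\item All those with $F=\bq$. These are the \emph{Picard modular groups}. Every non uniform arithmetic lattice of $SU(n,1)$ is commensurable to a conjugate of one of them.
\item The principal congruence subgroups attached to $E=\bq(e^{2\pi i/12})$ and to the form $|x_1|^2+\dots+|x_n|^2-\sqrt3|x_{n+1}|^2$, provided all prime factors of the level are $1$, $5$ or $7$ modulo $12$. These are cocompact.
\end{enumerate}
\end{ex}

Our first result concerns compact targets, all of them at once.

\begin{sthm}
\label{thmunitary}
Let $\Gamma\subset SU(n,1)$, $n\geq4$, be a pure congruence lattice, with finite generating set $S$. There exists $\epsilon>0$ with the following property. For every $m$, every homomorphism $\phi:\Gamma\to U(m)$ such that $\|\phi(s)-1\|\leq\epsilon$ in operator norm for all $s\in S$ has abelian image.
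\end{sthm}

This resembles the lemmas of Jordan and Zassenhaus, but the image is not assumed to be discrete. Call $\phi$ a \emph{congruence homomorphism} if its kernel is a congruence lattice. Applying Theorem \ref{thmunitary} to this kernel gives the following.

\begin{scor}
Let $\Gamma$ be a Picard modular group, $n\geq4$, and $G$ a compact Lie group. All homomorphisms close to a congruence homomorphism $\phi:\Gamma\to G$ have virtually abelian image. If $G$ is connected and non abelian, $\phi$ is rigid.
\end{scor}

Next we allow any target. A \emph{vertical translation} is an element of the center of a maximal unipotent subgroup of $SU(n,1)$.

\begin{sthm}
\label{thmgeneral}
Let $\Gamma$ be a Picard modular group, $n\geq4$. Let $G$ be a real linear algebraic group and $\phi:\Gamma\to G$ a congruence homomorphism. Let $\phi'$ be close enough to $\phi$, and assume that $\phi'$ maps vertical translations to semisimple elements. Then $\phi'(\Gamma)$ is virtually solvable. If its Zariski closure is reductive, it is virtually abelian.
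\end{sthm}

In geometric terms: on a smooth toroidal compactification of a Picard modular variety of dimension $\geq4$, a semisimple local system close to the trivial one is a sum of local systems of rank one.

Both theorems come from a property of the kernel of the cup-product.

\begin{sthm}
\label{thmcup}
Let $\Gamma\subset SU(n,1)$, $n\geq4$, be a pure congruence lattice. Let $\kappa_1,\dots,\kappa_r\in\Lambda^2H^1(\Gamma,\br)$ belong to the kernel of the cup-product. If
$$\kappa_1\wedge\kappa_1+\dots+\kappa_r\wedge\kappa_r=0\quad\text{in }\Lambda^4H^1(\Gamma,\br),$$
then $\kappa_1=\dots=\kappa_r=0$.
\end{sthm}

The case $r=1$ is about decomposable bivectors, as in the theorem of Castelnuovo and de Franchis. Allowing all $r$ is what gives control on representations of all dimensions.

\begin{rem}
These results answer only part of Question \ref{question}. We do not treat non congruence subgroups, lattices with several CM types, or deformations of homomorphisms with infinite image. We have not been able to remove the assumption on vertical translations in Theorem \ref{thmgeneral}. The proofs use the published description of $H^1$ recalled in Theorem \ref{liu}, which relies on the endoscopic classification for unitary groups.
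\end{rem}

\subsection{Tools}

The Siegel--Weil formula expresses the integral of a product of four theta series as a sum over the Lagrangian subspaces of a $4$-dimensional space over $E$. Such a Lagrangian is the graph of an isometry between two definite planes. It is usually also the graph of an isometry between two indefinite planes. The identity $\sum\kappa_\alpha\wedge\kappa_\alpha=0$ allows us to pass from one reading to the other.

We then insert in the sum the factor $\log|x|_v$, where $x\in E$ is a matrix entry of the isometry and $v$ is a place of $E$. The result turns out to be $\geq0$ for every $v$. At finite places, this comes from the ultrametric structure of the projective line. At infinite places, it comes from the fact that $\log\cosh$ of the hyperbolic distance is a kernel of negative type (J.~Faraut and K.~Harzallah, \cite{FH}). By the product formula, all these quantities vanish, and the equality case at infinity gives Theorem \ref{thmcup}.

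The use of a mixed model of the Weil representation to prove positivity goes back to J.-S.~Li, \cite{Li1}.

\subsection{Organization of the paper}

Section \ref{second} derives Theorem \ref{thmunitary} from Theorem \ref{thmcup}. Theta series are introduced in section \ref{theta}. The archimedean inequality is proven in section \ref{indef}, and Theorem \ref{thmcup} in section \ref{main}. Section \ref{noncompact} contains the proof of Theorem \ref{thmgeneral}. A convergence estimate is deferred to the appendix.

\section{Second order estimates}
\label{second}

In this section we assume Theorem \ref{thmcup}. Write $H^1=H^1(\Gamma,\br)$. For $u\in H^1\otimes\mathfrak g$, let $[u\wedge u]\in\Lambda^2H^1\otimes\mathfrak g$ be the formal bracket and $[u\smile u]\in H^2(\Gamma,\br)\otimes\mathfrak g$ its image. The first one vanishes if and only if the coefficients of $u$ commute with each other. Equip $\mathfrak u(m)$ with the Hilbert--Schmidt norm $|\cdot|$.

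\begin{lemma}
\label{uniform}
If $\Gamma$ is pure, there is a constant $C$ such that $|[u\wedge u]|\leq C|[u\smile u]|$ for all $m$ and all $u\in H^1\otimes\mathfrak u(m)$.
\end{lemma}

\begin{proof}
Consider the tensors $R=\sum\kappa_\alpha\otimes\kappa_\alpha\in S^2\Lambda^2H^1$ with $\sum|\kappa_\alpha|^2=1$ and $\sum\kappa_\alpha\wedge\kappa_\alpha=0$. They form a compact set. The sum of the squared norms of the images of the $\kappa_\alpha$ in $H^2$ is a linear function of $R$. It is positive on this set by Theorem \ref{thmcup}, hence bounded below.

Now take for $\kappa_\alpha$ the components of $[u\wedge u]$ in an orthonormal basis of $\mathfrak u(m)$. The Jacobi identity and the invariance of the inner product give $\sum\kappa_\alpha\wedge\kappa_\alpha=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thmunitary}}

Write $\Gamma=\mathbb F/\mathcal N$ with $\mathbb F$ free on $S$. Let $X_s=\log\phi(s)$, extended to a linear map $X:\br^S\to\mathfrak u(m)$, and let $c=\max|[X_s,X_{s'}]|$. All implied constants below are independent of $m$ and $\phi$.

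Since $|[Y,Y']|\leq2\|Y\|\,|Y'|$, the Campbell--Hausdorff formula gives, for a fixed word $\rho\in\mathcal N$ and small $\epsilon$,
\begin{equation}
\label{bch}
0=X(\ell_\rho)+[X\wedge X](b_\rho)+O(\epsilon c).
\end{equation}
Here $\ell_\rho\in\br^S$ and $b_\rho\in\Lambda^2\br^S$ depend only on $\rho$, and the error is measured with $|\cdot|$.

Finitely many $\ell_\rho$ span the kernel $I$ of $\br^S\to H_1(\Gamma,\br)$. So $|X(v)|=O(c)$ for unit vectors $v\in I$, and $|[X(v),X_s]|=O(\epsilon c)$. Let $u\in H^1\otimes\mathfrak u(m)$ be the restriction of $X$ to a fixed complement of $I$. Then
$$c=O(|[u\wedge u]|)+O(\epsilon c).$$

By Hopf's formula, the images in $\Lambda^2H_1(\Gamma,\br)$ of the $b_\rho$, $\rho\in\mathcal N\cap[\mathbb F,\mathbb F]$, span the image of the transpose of the cup-product (see \cite{Su}). For these words $\ell_\rho=0$, so (\ref{bch}) yields $|[u\smile u]|=O(\epsilon c)$. With Lemma \ref{uniform}, we get $c=O(\epsilon c)$. If $\epsilon$ is small, $c=0$. \qed

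\section{Theta series}
\label{theta}

\subsection{The Siegel--Weil formula}

Let $\psi$ be the character of $\ba/F$ obtained from a nontrivial character of $\ba_\bq/\bq$ by the trace. Let $W$ be a skew-Hermitian space over $E$. Then $V\otimes_EW$ is a symplectic space over $F$. Let $S(W)$ be the space of smooth functions on its adelic Heisenberg group which are left invariant under rational points and have central character $\psi$, with the $L^2$ inner product. We view them as functions on $(V\otimes W)(\ba)$. We use the following standard facts.
\begin{itemize}
\item $S(W)=S_\infty(W)\otimes S_f(W)$ carries the Weil representation of $SU(V)(\ba)$, and $g\mapsto(g\Xi)(0)$ is automorphic for $\Xi\in S(W)$.
\item Orthogonal sums correspond to products of functions. Changing the sign of the form, $W\mapsto W^-$, corresponds to complex conjugation.
\item An isometry $\gamma:W\to W'$ acts by $(\gamma\Xi)(x)=\Xi(\gamma^{-1}x)$, and commutes with $SU(V)(\ba)$.
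\end{itemize}
All isometries and subspaces are defined over $E$.

If $Y\subset W$ is Lagrangian, let $I_Y(\Xi)$ be the mean value of $\Xi$ on the compact group $(V\otimes Y)(F)\backslash(V\otimes Y)(\ba)$. If $W=P\oplus P'^-$ and $Y$ is the graph of an isometry $\gamma:P\to P'$, then
\begin{equation}
\label{graph}
I_Y(\Xi\otimes\overline{\Xi'})=\langle\gamma\Xi,\Xi'\rangle.
\end{equation}

\begin{Prop}
\label{SW}
Let $W$ have dimension $2$ or $4$ and be split at all real places. Let $\Xi\in S(W)$ be polynomial in the Fock model at infinity. Then, for the invariant probability measure,
$$\int_{SU(V)(F)\backslash SU(V)(\ba)}(g\Xi)(0)\,dg=\sum_{Y\text{ Lagrangian}}I_Y(\Xi).$$
\end{Prop}

\begin{proof}
Extend the Weil representation to $U(V)(\ba)$ using the trivial splitting character. Since $N>\dim W$, the integrals and the sum converge absolutely. If $W$ is split, the formula with $U(V)$ in place of $SU(V)$ is the Siegel--Weil formula, \cite{We}, \cite{Ic}: the right hand side is the Siegel Eisenstein series at the identity.

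By Fourier expansion in $\det g$, it remains to check the following. If the integral over $U(V)$ against an automorphic character $\xi\circ\det$ is not identically zero, then $\xi=1$ and $W$ is split.

At a split prime $\fp$, such an integral gives a distribution on $N\times\dim W$ matrices which is an eigenvector of $GL_N(F_\fp)$. On the matrices of rank $j<N$, the only possible eigencharacter is a real power of $|\det|$. As $\xi$ is unitary, $\xi_\fp=1$. This holds at all split primes, so $\xi=1$.

Thus the trivial representation of $U(V_\fp)$ occurs in the theta correspondence with $W_\fp$, for every $\fp$. By the conservation relation, \cite{SZ}, its first occurrence in the non split even Witt tower is in dimension $2N+2>4$. So $W$ is split at all places, hence split.
\end{proof}

\subsection{Holomorphic $1$-forms}

Let $\Phi$ be a CM type of $E$ containing $\sigma_0$. A \emph{$\Phi$-line} is $W=E$ with a form $e\,y\bar y'$, where $\bar e=-e$ and $\Im m\,\sigma(e)>0$ for all $\sigma\in\Phi$. We fix the sign of $\psi$ so that the Fock model at $\sigma\in\Phi$ is the symmetric algebra of
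$$(V_\sigma^+\otimes W)\oplus\overline{V_\sigma^-\otimes W}.$$
Here $V_\sigma=V_\sigma^+\oplus V_\sigma^-$ is the splitting into positive and negative parts; at $\sigma_0$ it is given by a base point of the ball. Let $v\in S_\infty(W)$ be the vacuum and $u_1,\dots,u_n$ an orthonormal basis of $V_{\sigma_0}^+$. For $f\in S_f(W)$, the function
$$\theta(f)(g)=\sum_{j=1}^n\big(g(u_jv\otimes f)\big)(0)\,dz_j$$
defines a holomorphic $1$-form on the ball, invariant under a congruence lattice, \cite{Ka}, \cite{Sh}. Let $\Omega_\Phi$ be the span of these forms, over all $\Phi$-lines. Let $H^{1,0}(\Gamma)$ be the space of $\Gamma$-invariant forms in $\sum_\Phi\Omega_\Phi$.

If $\Gamma$ is neat, let $X$ be the ball quotient and $\bar X$ its toroidal compactification. It is a smooth projective variety. The boundary $D=\bar X\setminus X$ is empty if $F\neq\bq$. Otherwise it is a disjoint union of abelian varieties with negative normal bundles. Hence $H^1(\bar X)=H^1(X)$.

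\begin{thm}
\label{liu}
{\em (Y.~Liu, \cite{Liu}, Proposition 4.13 and Appendix D; see also \cite{BMM} for the cocompact case).} If $\Gamma$ is neat, $H^{1,0}(\Gamma)$ is the space of all holomorphic $1$-forms on $\bar X$. More precisely, in the limit over all levels, the first cohomology of the Shimura variety of $U(V)$ is a direct sum of pairwise non isomorphic irreducible $U(V)(\ba_f)$-modules, which are theta lifts of characters of $U(1)$.
\end{thm}

Taking invariants, we get $H^1(\Gamma,\bc)=H^{1,0}(\Gamma)\oplus\overline{H^{1,0}(\Gamma)}$ for every congruence lattice.

\begin{Def}
\label{defpure}
$\Gamma$ is \emph{pure} if $H^{1,0}(\Gamma)\subset\Omega_\Phi$ for some $\Phi$.
\end{Def}

\begin{proof}[Proof of Example \ref{expure}]
If $F=\bq$, there is only one $\Phi$.

In the second case, $F=\bq(\sqrt3)$, the extension $E/F$ is unramified at all finite primes, and the primes of $F$ dividing the level are split. By averaging, $H^{1,0}(\Gamma)$ is spanned by forms $\theta(f)$ with $f\neq0$ fixed by $K$.

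Let $\fp$ be inert. Then $K$ contains the special unitary group of the unimodular lattice spanned by the first two coordinates, a copy of $SL_2(\cO_\fp)$. It acts through the Weil representation of the quadratic form $c\,y\bar y$ on $E_\fp$, where $c\in F_\fp$ is a fixed multiple of $e$. A fixed vector and its Fourier transform are both supported in $M=\{y\,|\,\psi(c\,y\bar y\,\cO_\fp)=1\}$. So $M$ contains its dual lattice. This determines the parity of $\ord_\fp(e)$.

Therefore, if two lines $e$ and $e'$ contribute, $e/e'$ is a local norm at all finite primes. It is positive at $\sigma_0$. By Hilbert reciprocity it is positive at the other real place, so the two lines have the same type.
\end{proof}

\subsection{Inner products}

From now on $\Phi$ is fixed, and \emph{line} means $\Phi$-line. If $W$ and $W'$ are lines, we call $W\oplus W'$ a \emph{definite plane} and $W\oplus W'^-$ an \emph{indefinite plane}. An isometry $\gamma$ between two such spaces has a matrix $(\gamma_{ij})$ over $E$. For $\sigma\in\Phi$, let
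$$\gamma^\sigma_{ij}=\sigma(\gamma_{ij})\,|\sigma(e_i/e_j)|^{1/2}$$
be its matrix in normalized bases. It belongs to $U(1)$, $U(2)$ or $U(1,1)$.

For lines and definite planes, we split the action of $\gamma$ as $\gamma_\infty\otimes\gamma_f$, where $\gamma_\infty$ fixes the vacuum. For lines, $\gamma_\infty$ multiplies $u_jv$ by $\gamma^{\sigma_0}$. For planes, it multiplies $u_jv\otimes u_kv-u_kv\otimes u_jv$ by $\det\gamma^{\sigma_0}$. Since these spaces are anisotropic, all Lagrangians are graphs. So Proposition \ref{SW} and (\ref{graph}) give the $L^2$ inner products of the forms $\theta_i=\theta(f_i)$, $f_i\in S_f(W_i)$:
\begin{align}
(\theta_1,\theta_2)&=n\sum_{t}t^{\sigma_0}\langle t_ff_1,f_2\rangle,\label{ip1}\\
(\theta_1\wedge\theta_2,\theta_3\wedge\theta_4)&=n(n-1)\sum_{\gamma}\det(\gamma^{\sigma_0})\langle\gamma_f(f_1\otimes f_2),f_3\otimes f_4\rangle.\label{ip2}
\end{align}
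The sums are over all isometries $t:W_1\to W_2$ and $\gamma:W_1\oplus W_2\to W_3\oplus W_4$.

\section{Indefinite planes}
\label{indef}

\subsection{The archimedean factor}

For $h\in U(1,1)$, let $A(h)=h_{11}$ and $\tau(h)=h_{21}/h_{11}$. Then $1-|\tau|^2=|A|^{-2}$, and
\begin{equation}
\label{cocycle}
A(h'^{-1}h)=A(h)\overline{A(h')}\,\big(1-\tau(h)\overline{\tau(h')}\big).
\end{equation}
On the group $\mathcal U=U(1,1)^\Phi$, with coordinates $A_\sigma$ and $\tau_\sigma$, put
$$k=\prod_\sigma\overline{A_\sigma}^{\,-N},\qquad a=\prod_\sigma|A_\sigma|.$$
The function $k$ is a diagonal coefficient of a discrete series representation. So, for a suitable Haar measure,
\begin{equation}
\label{schur}
\int_{\mathcal U}k(g^{-1}h)\overline{k(g^{-1}h')}\,dg=k(h'^{-1}h).
\end{equation}
The function $a^{-s}$ is integrable for $s>2$, and $a(hh')\leq C\,a(h)a(h')$. As $N\geq5$, it follows that
\begin{equation}
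\label{archbound}
\int_{\mathcal U}\big(a(g^{-1}h)a(g^{-1}h')\big)^{-N+1/4}\,dg\leq C\,a(h'^{-1}h)^{-5/2}.
\end{equation}

An isometry $\delta$ between indefinite planes defines an element $(\delta^\sigma)$ of $\mathcal U$, still denoted by $\delta$. If $V_\sigma$ has signature $(p,q)$, the vacuum coefficient of the Weil representation of $U(1,1)$ is $\bar A^{-p}A^{-q}$, up to a power of the determinant which depends on the splitting. This is a Gaussian integral. The conjugate goes with $V_\sigma^+$ because, for a positive line, the vacuum generates the relative weights $(t\bar s)^j$, $j\geq0$, of $\mathrm{diag}(t,s)$.

Since $h_{22}=\bar A\det h$, we may therefore write $\delta=\delta_\infty\otimes\delta_f$, compatibly with composition, in such a way that
\begin{equation}
\label{vacuum}
\langle\delta_\infty v,v\rangle=k(\delta)\,\delta^{\sigma_0}_{22}/\delta^{\sigma_0}_{11}.
\end{equation}

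\subsection{The mixed model}

For each prime $\fp$ of $F$, choose a totally isotropic $E_\fp$-submodule $T_\fp\subset V_\fp$ as follows. If $\fp$ is not split, $T_\fp$ is a plane; it exists because $N\geq5$. If $\fp=\fP\bar\fP$ is split, $T_\fp$ is the sum of a plane in $V_\fP$ and of its annihilator in $V_{\bar\fP}$. Choose bases of the intersections of these spaces with a fixed lattice of $V$.

For any $W$, the restricted product of the $T_\fp\otimes W$ is an abelian subgroup of the Heisenberg group. Let $Z(W)$ be its Pontryagin dual. A point of $Z(W)$ consists of at least two linear forms on $W_\fP$ for each prime $\fP$ of $E$. Diagonalizing this subgroup realizes the elements of $S_f(W)$ as bounded, compactly supported functions on $Z(W)$ with values in a Hilbert space. This is the mixed model, \cite{MVW}, chapter 2.

An isometry $\gamma:P\to P'$ induces a linear isomorphism $Z(P)\to Z(P')$. Since $\gamma_f$ intertwines the Heisenberg actions, this isomorphism maps the measure $\langle\Psi(z),\Psi'(z)\rangle dz$ to $\langle\gamma_f\Psi(z),\gamma_f\Psi'(z)\rangle dz$.

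A \emph{weight} is a function on $Z(P)$ which depends only on the component at one prime of $F$, and is locally in $L^q$ for all $q<\infty$. Let $L$ and $L'$ be the standard lattices in $P$ and $P'$, and $i(\gamma)=[L':L'\cap\gamma L]$. Put $a(\gamma)=1$ for lines and definite planes. The next lemma is proven in the appendix.

\begin{lemma}
\label{converge}
Let $P$ and $P'$ be both lines, both definite planes or both indefinite planes. Let $\Psi\in S_f(P)$, $\Psi'\in S_f(P')$, and let $w$ be a weight on $Z(P')$. Then
$$\sum_{\gamma:P\to P'}i(\gamma)^{1/8}a(\gamma)^{-5/2}\int|w(z)|\,\|\gamma_f\Psi(z)\|\,\|\Psi'(z)\|\,dz\leq C\|w\|_{L^{8N}(B)},$$
where the constant $C$ and the compact set $B$ do not depend on $w$.
\end{lemma}

\subsection{The archimedean inequality}

Fix finitely many pairwise non isometric lines. Let $\mathcal P$ be the set of indefinite planes built from them. For each $Q\in\mathcal P$, let $\Psi_Q\in S_f(Q)^{\oplus r}$. To an isometry $\delta:Q\to Q'$ between elements of $\mathcal P$, attach the measure
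$$\nu_\delta=k(\delta)\,\langle\delta_f\Psi_Q(z),\Psi_{Q'}(z)\rangle\,dz$$
on $Z(Q')$, and its total mass $c(\delta)$. The symbol $\sum_\delta$ denotes a sum over all $Q$, $Q'$ and $\delta$.

\begin{Prop}
\label{arch}
Assume that $\sum_\delta c(\delta)=0$. Then
\begin{enumerate}
\item $\sum_\delta\int w_{Q'}\,d\nu_\delta=0$ for all weights $w_{Q'}$ on the spaces $Z(Q')$, and $\sum_\delta b_Q\,c(\delta)=0$ for all constants $b_Q$;
\item $\sum_\delta c(\delta)\log|A_\sigma(\delta)|^2\leq0$ for every $\sigma\in\Phi$;
\item if equality holds in (2) for some $\sigma$, then for each $Q$, the sum of $c(t)$ over the diagonal isometries $t:Q\to Q$ vanishes.
\end{enumerate}
\end{Prop}

\begin{proof}
\emph{Unfolding.} Fix $Q_0\in\mathcal P$ and consider only the planes isometric to $Q_0$. Let $\Delta$ be the set of isometries from these planes to $Q_0$. The group $\mathcal G$ of isometries of $Q_0$ acts freely on $\Delta$, with one orbit for each $Q$. Choose representatives $\delta_Q$. For $\delta\in\Delta$ with source $Q$, define a function on $Z(Q_0)\times\mathcal U$ by
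$$\eta_\delta(z,g)=k(g^{-1}\delta)\,\delta_f\Psi_Q(z).$$
By (\ref{schur}), $\int\langle\eta_\delta,\eta_{\delta'}\rangle=c(\delta'^{-1}\delta)$. The group $\mathcal G$ acts on $Z(Q_0)\times\mathcal U$ and permutes the measures $\langle\eta_\delta,\eta_{\delta'}\rangle\,dz\,dg$, as well as the measures $\|\eta_\delta\|\|\eta_{\delta'}\|\,dz\,dg$.

Let $\beta=\sum_Q\|\eta_{\delta_Q}\|$ and $\tilde\beta=\sum_{\delta\in\Delta}\|\eta_\delta\|$. By (\ref{archbound}) and Lemma \ref{converge}, $\int\beta\tilde\beta<\infty$. So $\tilde\beta$ is finite almost everywhere on $\{\beta>0\}$, hence on its translates, hence almost everywhere. Put $\chi=\beta/\tilde\beta$ where $\tilde\beta>0$, and $\chi=0$ elsewhere. The translates of $\chi$ under $\mathcal G$ add up to $1$ where $\tilde\beta>0$. Therefore, for $\ell=1$ or $\ell=\log|A_\sigma|^2$,
\begin{equation}
\label{unfold}
\sum_\delta c(\delta)\ell(\delta)=\int\chi\sum_{\delta,\delta'\in\Delta}\ell(\delta'^{-1}\delta)\langle\eta_\delta,\eta_{\delta'}\rangle.
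\end{equation}
The same two estimates give
$$\int\chi\Big(\sum_{\delta\in\Delta}a(g^{-1}\delta)^{1/4}\|\eta_\delta\|\Big)^2<\infty,$$
which justifies (\ref{unfold}) and the rearrangements below.

With $\ell=1$, the right hand side of (\ref{unfold}) is $\int\chi\|\sum\eta_\delta\|^2$. So each isometry class contributes a nonnegative amount to $\sum c(\delta)$. The assumption implies that, for each class,
\begin{equation}
\label{poincare}
\sum_{\delta\in\Delta}\eta_\delta=0\quad\text{almost everywhere.}
\end{equation}

\emph{Proof of (1).} Take the inner product of (\ref{poincare}) with $\eta_{\delta_{Q'}}$, multiply by the weight $w_{Q'}$ transported by $\delta_{Q'}$, and integrate. This is allowed by Lemma \ref{converge}, and gives the first assertion. The second follows, since $c(\delta^{-1})=\overline{c(\delta)}$.

\emph{Proof of (2).} Write $A_\delta=A_\sigma(g^{-1}\delta)$ and $\tau_\delta=\tau_\sigma(g^{-1}\delta)$. By (\ref{cocycle}),
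$$\log|A_\sigma(\delta'^{-1}\delta)|^2=\log|A_\delta|^2+\log|A_{\delta'}|^2-\sum_{j\geq1}\frac1j\big(\tau_\delta^j\bar\tau_{\delta'}^j+\bar\tau_\delta^j\tau_{\delta'}^j\big).$$
The sum of the absolute values in this series is at most a constant times $1+\log|A_\delta|$. Insert the formula in (\ref{unfold}). The first two terms disappear by (\ref{poincare}), and
$$\sum_\delta c(\delta)\log|A_\sigma(\delta)|^2=-\sum_{j\geq1}\frac1j\int\chi\Big(\Big\|\sum_{\Delta}\tau_\delta^j\eta_\delta\Big\|^2+\Big\|\sum_{\Delta}\bar\tau_\delta^j\eta_\delta\Big\|^2\Big)\leq0.$$

\emph{Proof of (3).} In case of equality, $\sum\tau_\delta^j\eta_\delta=0$ almost everywhere, for all $j\geq0$. For almost every $z$, these series converge absolutely and locally uniformly in $g$, so they vanish for all $g$. Fix such a $z$. Let $\mu$ be the finite vector valued measure on the unit disc which has mass $k(\delta)\delta_f\Psi_Q(z)$ at $\tau_\sigma(\delta)$, for each $\delta\in\Delta$.

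Take $g$ trivial away from $\sigma$, and let $b=\tau_\sigma(g)$. By (\ref{cocycle}), $\mu$ kills the functions $(1-b\bar\tau)^{-N}(g^{-1}\tau)^j$, where $g^{-1}$ acts by a M\"obius map. Now $\tau$ is a uniformly convergent power series in $g^{-1}\tau$. So $\mu$ kills $(1-b\bar\tau)^{-N}\tau^j$ for all $j$ and all $|b|<1$, hence all polynomials in $\tau$ and $\bar\tau$. Thus $\mu=0$.

The point $\tau_\sigma(\delta)$ determines the images under $\delta$ of the two summands of $Q$. As our lines are pairwise non isometric, it determines $Q$, and it determines $\delta$ up to a diagonal isometry of $Q$. The vanishing of the atom of $\mu$ at $\tau_\sigma(\delta_Q)$ therefore reads
$$\sum_tk(t)\,(\delta_Qt)_f\Psi_Q(z)=0.$$
Take the inner product with $(\delta_Q)_f\Psi_Q(z)$ and integrate in $z$.
\end{proof}

\section{Proof of Theorem \ref{thmcup}}
\label{main}

\subsection{The assumptions in coordinates}

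By (\ref{ip1}), non isometric lines give orthogonal forms. So we can choose finitely many pairwise non isometric lines, and an orthonormal family $\theta_i=\theta(f_i)$ whose span contains $H^{1,0}(\Gamma)$, where $f_i\in S_f(W_i)$ and each $W_i$ is one of these lines. Write $\kappa_\alpha=\kappa'_\alpha+\kappa''_\alpha+\overline{\kappa'_\alpha}$, with
$$\kappa'_\alpha=\frac12\sum p^\alpha_{ij}\,\theta_i\wedge\theta_j,\qquad\kappa''_\alpha=\sqrt{-1}\sum q^\alpha_{ij}\,\theta_i\wedge\bar\theta_j.$$
The matrix $p^\alpha$ is skew-symmetric and $q^\alpha$ is Hermitian.

To lighten notation, the symbols $1,2,3,4$ will stand for four arbitrary indices. The $(2,2)$ part of the identity $\sum\kappa_\alpha\wedge\kappa_\alpha=0$ is
\begin{equation}
\label{bianchi}
\sum_\alpha p^\alpha_{12}\overline{p^\alpha_{34}}=R_{1234}-R_{1243},\quad\text{where}\quad R_{1234}=\sum_\alpha q^\alpha_{14}q^\alpha_{23}.
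\end{equation}

The vanishing of the cup-products implies
\begin{equation}
\label{null}
\sum p^\alpha_{ij}\,\theta_i\wedge\theta_j=0\ \text{ as a $2$-form},\qquad\tr q^\alpha=0.
\end{equation}
Indeed, pass to a neat subgroup. The class of $\kappa_\alpha$ in $H^2(\bar X)$ dies on $X$, so it is a combination of boundary divisors. In particular it has type $(1,1)$, which gives the first identity. Its product with $(K_{\bar X}+D)^{n-1}$ vanishes, since $K_{\bar X}+D$ is trivial on $D$. By \cite{Mu}, this product is a nonzero multiple of $\int_X\kappa''_\alpha\wedge\omega^{n-1}$, where $\omega$ is the invariant K\"ahler form. This gives the second identity.

\subsection{Two readings of a Lagrangian}

For an isometry $\gamma:W_1\oplus W_2\to W_3\oplus W_4$, consider the measure
$$\lambda^{1234}_\gamma=\det(\gamma^{\sigma_0})\,\langle\gamma_f(f_1\otimes f_2)(z),(f_3\otimes f_4)(z)\rangle\,dz$$
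on $Z(W_3)\times Z(W_4)$.

Fix a prime $\fP$ of $E$. Given a point of $Z(W_i)$, let $z_i\in E_\fP^2$ be the pair of values of its first two linear forms on the basis vector of $W_i$. Let $w$ be one of the two weights
$$w(z,z')=1,\qquad w(z,z')=-\log|\det(z,z')|_\fP.$$

By (\ref{ip2}) and (\ref{null}), the sum $\sum_{1,2}p^\alpha_{12}\sum_\gamma\int w'\,d\lambda^{1234}_\gamma$ vanishes for every locally constant function $w'$. Indeed, $\overline{w'}\cdot(f_3\otimes f_4)$ is a finite sum of pure tensors. By Lemma \ref{converge}, the same is true for $w'=w(z_3,z_4)$. Multiply by $\overline{p^\alpha_{34}}$, sum, and use (\ref{bianchi}). Exchanging $3$ and $4$ preserves $w$ and changes the sign of $\det\gamma^{\sigma_0}$, so the two terms of (\ref{bianchi}) contribute equally. We obtain
\begin{equation}
\label{definite}
\sum_{1,2,3,4}R_{1234}\sum_\gamma\int w(z_3,z_4)\,d\lambda^{1234}_\gamma=0.
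\end{equation}
We split this sum according to the entry $\gamma_{42}$ of $\gamma=\left(\begin{smallmatrix}\gamma_{31}&\gamma_{32}\\\gamma_{41}&\gamma_{42}\end{smallmatrix}\right)$.

\medskip
\emph{Terms with $\gamma_{42}=0$.} Then $\gamma$ consists of isometries $t:W_1\to W_4$ and $t':W_2\to W_3$, and $\det\gamma^{\sigma_0}=-t^{\sigma_0}t'^{\sigma_0}$. These terms add up to $-\sum_\alpha\iint w\,dm_\alpha\,dm_\alpha$, where $m_\alpha$ is the image in $E_\fP^2$ of the measure
$$\sum_{i,j}q^\alpha_{ij}\sum_{t:W_i\to W_j}t^{\sigma_0}\langle t_ff_i(z),f_j(z)\rangle\,dz.$$
By (\ref{ip1}) and (\ref{null}), the total mass of $m_\alpha$ is $\frac1n\tr q^\alpha=0$.

\medskip
\emph{Terms with $\gamma_{42}\neq0$.} Then the graph $Y$ of $\gamma$ is also the graph of the isometry
$$\delta=\frac1{\gamma_{42}}\begin{pmatrix}\det\gamma&\gamma_{32}\\-\gamma_{41}&1\end{pmatrix}:W_1\oplus W_4^-\to W_3\oplus W_2^-.$$
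Each isometry $\delta$ between these indefinite planes arises from exactly one $\gamma$, since definite planes are anisotropic. Write $x(\delta)=\gamma_{42}$. The same formula relates $\delta^\sigma$ and $\gamma^\sigma$. In particular $\det\gamma^{\sigma_0}=\delta^{\sigma_0}_{11}/\delta^{\sigma_0}_{22}$, and
\begin{equation}
\label{entry}
-\log|\sigma(x(\delta))|^2=\log|A_\sigma(\delta)|^2+\log|\sigma(e_4)|-\log|\sigma(e_2)|.
\end{equation}

Evaluate $I_Y$ on the product of the vacuum with $f_1\otimes f_2\otimes\bar f_3\otimes\bar f_4$, using (\ref{graph}) in both ways. With (\ref{vacuum}), this gives
$$\det(\gamma^{\sigma_0})\langle\gamma_f(f_1\otimes f_2),f_3\otimes f_4\rangle=k(\delta)\langle\delta_f(f_1\otimes\bar f_4),f_3\otimes\bar f_2\rangle.$$
The identity persists if each $f_i$ is multiplied by a locally constant function on $Z(W_i)$. So it is an identity between measures on the annihilator of $Y$. On this annihilator, $z_2=\gamma_{32}z_3+\gamma_{42}z_4$, and so
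\begin{equation}
\label{plucker}
\det(z_3,z_2)=x(\delta)\det(z_3,z_4).
\end{equation}
(Complex conjugation changes $z_i$ to $-z_i$, which does not affect $w$.)

Now let $\Psi_Q\in S_f(Q)^{\oplus r}$ have components $\sum q^\alpha_{ij}\,f_i\otimes\bar f_j$, the sum being over the pairs with $W_i\oplus W_j^-=Q$. Define $\nu_\delta$ and $c(\delta)$ as in Proposition \ref{arch}. Since $R_{1234}=\sum_\alpha q^\alpha_{14}\overline{q^\alpha_{32}}$, equation (\ref{definite}) with $w=1$ becomes
$$\sum_\delta c(\delta)=0.$$
Thus Proposition \ref{arch} applies.

For the logarithmic weight, (\ref{plucker}) gives $w(z_3,z_4)=w(z_3,z_2)+\log|x(\delta)|_\fP$. The term $w(z_3,z_2)$ is a weight on the target of $\delta$, so it contributes $0$ by Proposition \ref{arch}(1). Equation (\ref{definite}) becomes
\begin{equation}
\label{local}
\sum_\delta c(\delta)\log|x(\delta)|_\fP=\sum_\alpha\iint-\log|\det(z,z')|_\fP\,dm_\alpha(z)\,dm_\alpha(z').
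\end{equation}

\subsection{The inequality at finite places}

\begin{lemma}
\label{finite}
The right hand side of (\ref{local}) is $\geq0$.
\end{lemma}

\begin{proof}
For $z\in E_\fP^2\setminus\{0\}$, let $\ord(z)$ be the least valuation of a coordinate, and $[z]_j$ the image of $z$ in $\mathbb P^1(\cO_E/\fP^j)$. Then
$$\ord\det(z,z')=\ord(z)+\ord(z')+\#\{j\geq1\,|\,[z]_j=[z']_j\}.$$
All terms are integrable by Lemma \ref{converge}. The first two contribute $0$, because $m_\alpha$ has total mass $0$. The third contributes
$$\sum_{j\geq1}\ \sum_{y\in\mathbb P^1(\cO_E/\fP^j)}m_\alpha(\{z\,|\,[z]_j=y\})^2.$$
The sets appearing here are invariant under scalars, so multiplication by their characteristic functions commutes with all $t_f$. Complex conjugation then exchanges the terms $(i,j,t)$ and $(j,i,t^{-1})$ in the definition of $m_\alpha$, since $q^\alpha$ is Hermitian. So the measures of these sets are real, and the sum is $\geq0$.
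\end{proof}

\subsection{The product formula}

We sum (\ref{local}) over all $\fP$. The number $i(\gamma)\gamma_{42}$ is an algebraic integer, and the archimedean absolute values of $\gamma_{42}$ are bounded. Hence
$$\sum_\fP\big|\log|\gamma_{42}|_\fP\big|\leq C(1+\log i(\gamma)),$$
and the double sum converges absolutely by Lemma \ref{converge}.

Apply the product formula and (\ref{entry}). The terms $\log|\sigma(e_4)|$ and $\log|\sigma(e_2)|$ depend only on the source and on the target of $\delta$ respectively, so they disappear by Proposition \ref{arch}(1). Lemma \ref{finite} then gives
$$\sum_{\sigma\in\Phi}\ \sum_\delta c(\delta)\log|A_\sigma(\delta)|^2\geq0.$$
By Proposition \ref{arch}(2), each inner sum is $\leq0$, so all of them vanish. By Proposition \ref{arch}(3), the sum of $c(\delta)$ over all diagonal $\delta$ is zero.

Diagonal $\delta$ correspond to diagonal $\gamma$. By (\ref{ip1}), that sum equals
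$$\frac1{n^2}\sum_{1,2,3,4}R_{1234}\,(\theta_1,\theta_3)(\theta_2,\theta_4)=\frac1{n^2}\sum_{\alpha,i,j}|q^\alpha_{ij}|^2.$$
So all $q^\alpha$ vanish. By (\ref{bianchi}), all $p^\alpha$ vanish too. \qed

\section{Non compact targets}
\label{noncompact}

In this section $F=\bq$. Until subsection \ref{proofgeneral}, $\Gamma$ is neat.

\subsection{Restriction to the cusps}

\begin{lemma}
\label{inject}
A holomorphic $1$-form on $\bar X$ whose restriction to $D$ vanishes is zero.
\end{lemma}

\begin{proof}
The restriction to a boundary component is the constant term at the corresponding cusp. So such a form is cuspidal. Cuspidal forms make up a $U(V)(\ba_f)$-submodule. By Theorem \ref{liu}, it suffices to see that none of the irreducible theta lifts occurring there is cuspidal.

Let $V_0$ be the anisotropic kernel of $V$. It is positive definite, of dimension $n-1\geq3$. By Rallis's tower property, \cite{Ra}, the lift of a character to $U(V)$ can be cuspidal only if its lift to $U(V_0)$ vanishes. All local lifts to $V_0$ are nonzero. At infinity, the character is that of the linear polynomials in the Fock model. At finite places, $V_0$ is isotropic, so we are in the stable range. As $\dim V_0>2$, the inner product formula converges absolutely and shows that the global lift is nonzero, \cite{Li2}.
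\end{proof}

\subsection{The quadratic cone}

Let $\mathfrak g=\mathfrak{gl}(m,\bc)$. In this subsection, $[\cdot,\cdot]$ is the cup-product bracket in $H^*(\bar X,\bc)\otimes\mathfrak g$, which is symmetric in degree $1$. Put $(\alpha\otimes M)^*=\bar\alpha\otimes M^*$, so that $[u,u']^*=-[u^*,u'^*]$. Let
$$\mathcal Q=\{u\in H^1(\bar X,\bc)\otimes\mathfrak g\,|\,[u,u]=0\}.$$

\begin{lemma}
\label{normal}
If $u\in\mathcal Q$ and $[u,u^*]=0$, the coefficients of $u$ commute.
\end{lemma}

\begin{proof}
For $s\in\bc$, the class $su-\bar su^*$ belongs to $H^1\otimes\mathfrak u(m)$ and its cup-square vanishes. By Lemma \ref{uniform}, its formal square vanishes. Take the coefficient of $s^2$.
\end{proof}

Fix a K\"ahler class $\omega$ on $\bar X$. Call $u$ \emph{minimal} if it has the least Hodge norm in its $GL(m,\bc)$-orbit. We use the theorem of G.~Kempf and L.~Ness, \cite{KN}: the orbit of a tuple of matrices is closed if and only if it contains a point of least norm, and such points are those where $\sum[M_j,M_j^*]=0$. The next lemma is the usual Hodge--Riemann argument of non abelian Hodge theory.

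\begin{lemma}
\label{HR}
Let $u=\vartheta_1+\vartheta_2^*\in\mathcal Q$ be minimal, with $\vartheta_1$ and $\vartheta_2$ of type $(1,0)$. Then $[\vartheta_1,\vartheta_2]=0$ and $[\vartheta_1,\vartheta_1^*]=[\vartheta_2,\vartheta_2^*]$.
\end{lemma}

\begin{proof}
Let $\rho=[\vartheta_1,\vartheta_2]$ and $\kappa=[\vartheta_1,\vartheta_1^*]-[\vartheta_2,\vartheta_2^*]$. Minimality means that $\kappa$ is primitive. Splitting $[u,u]=0$ into types shows that $u'=\vartheta_1^*-\vartheta_2$ also belongs to $\mathcal Q$. We have $[u,u']=\kappa-\rho-\rho^*$ and $\kappa^*=-\kappa$.

Write $(b,b')=\int\tr(b\wedge b')\,\omega^{n-2}$. The Jacobi identity gives
$$0=-\tfrac12([u,u],[u',u'])=([u,u'],[u,u'])=-(\kappa,\kappa^*)+2(\rho,\rho^*).$$
By the Hodge--Riemann relations, $\kappa=\rho=0$.
\end{proof}

\begin{Prop}
\label{cone}
If $u\in\mathcal Q$ has a closed orbit, its coefficients are simultaneously diagonalizable.
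\end{Prop}

\begin{proof}
We may assume that $u=\vartheta_1+\vartheta_2^*$ is minimal. Restrict to a component of $D$, with linear coordinates $y_j$. There $\vartheta_1=\sum M_j\,dy_j$ and $\vartheta_2=\sum M'_j\,dy_j$. The cohomology of a torus is an exterior algebra, so the matrices $M_j$ and $M_j'^*$ all commute with each other. Call them $B_1,B_2,\dots$. Lemma \ref{HR} gives $\sum[B_i,B_i^*]=0$. The identity
$$\sum_{i,j}|[B_i,B_j^*]|^2=\sum_{i,j}|[B_i,B_j]|^2+\Big|\sum_i[B_i,B_i^*]\Big|^2$$
shows that all $M_j$ and $M'_j$ are normal.

So the restriction of $\vartheta_1$ to $D$ is a tuple of normal matrices, and its orbit is closed. By Lemma \ref{inject}, the orbit of $\vartheta_1\in\mathcal Q$ is closed. Apply Lemmas \ref{HR} and \ref{normal} to a minimal point of this orbit. We find that the coefficients of $\vartheta_1$ commute.

By Lemma \ref{inject} again, these coefficients span the same space as the normal matrices $M_j$ coming from all the cusps. Commuting normal matrices commute with each other's adjoints, so $[\vartheta_1,\vartheta_1^*]=0$. With Lemma \ref{HR}, this gives $[u,u^*]=0$. By Lemma \ref{normal}, the coefficients of $u$ commute. A commuting tuple with closed orbit is diagonalizable.
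\end{proof}

\subsection{Proof of Theorem \ref{thmgeneral}}
\label{proofgeneral}

Embed $G$ in $GL(m,\bc)$. Replacing $\Gamma$ by a neat congruence subgroup of $\ker\phi$, we may assume that $\phi$ is trivial.

Let $\zeta$ generate the vertical translations of $\Gamma$ at a cusp. Some power $\zeta^j$, $j\geq1$, is the commutator of two elements which commute with $\zeta$. Taking determinants on generalized eigenspaces shows that the eigenvalues of $\phi'(\zeta)$ are roots of unity of order at most $jm$. If $\phi'$ is close to $\phi$, they are equal to $1$. Being semisimple, $\phi'(\zeta)$ is the identity. There are finitely many cusps, so $\phi'$ factors through $\pi_1(\bar X)$.

Let $\mathcal M$ be the variety of semisimple $m$-dimensional representations of $\pi_1(\bar X)$, up to conjugacy. By the theorem of Goldman and Millson, in the form given by C.~Simpson, \cite{Si}, section 10, its formal completion at the trivial representation is that of $\mathcal Q/\!/GL(m,\bc)$ at the origin. By Proposition \ref{cone}, this quotient is the image of $H^1(\bar X,\bc)\otimes\bc^m$. So it is an irreducible cone of dimension at most $m\,b_1(\bar X)$. An irreducible cone is analytically irreducible at its vertex. Hence the germ of $\mathcal M$ is irreducible, of dimension at most $m\,b_1(\bar X)$.

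Sums of $m$ characters form a closed subvariety of $\mathcal M$ whose dimension at the trivial representation is $m\,b_1(\bar X)$. They must therefore fill a neighborhood of that point. Thus, if $\phi'$ is close enough to $\phi$, its semisimplification is a sum of characters. So $\phi'(\Gamma)$ is solvable, and abelian if its Zariski closure is reductive. \qed

\section{Appendix : Proof of Lemma \ref{converge}}

Choose an integer $b$ such that $\Psi$ is supported in the compact open subgroup $B_P\subset Z(P)$ of tuples of linear forms which are integral on $bL$, and likewise for $\Psi'$ and $B=B_{P'}$. Up to a constant factor, $\|\gamma_f\Psi(z)\|$ is bounded by the $L^2$-normalized characteristic function of $\gamma B_P$.

Let $i_\fp$ be the local factor of $i(\gamma)$ at a prime $\fp$ of $F$. We compute the inner product of the normalized characteristic functions of $\gamma B_P$ and $B$ at $\fp$. If $\fp$ is not split, each of the two linear forms contributes $i_\fp^{-1}$. If $\fp$ is split, the elementary divisor theorem shows that each of the $N$ linear forms contributes $i_\fp^{-1/2}$. So the local factor is $i_\fp^{-s_\fp}$, where $s_\fp=2$ in the first case and $s_\fp=N/2\geq5/2$ in the second.

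At $\fp$, the intersection $\gamma B_P\cap B$ has index at most $i_\fp^N$ in $B$. By H\"older's inequality, inserting $|w|$ costs a factor at most $C\,i(\gamma)^{1/8}\|w\|_{L^{8N}(B)}$. It remains to prove that
$$\sum_\gamma a(\gamma)^{-5/2}\prod_\fp i_\fp^{-s_\fp+1/4}<\infty.$$

Group the terms according to the lattice $M=\gamma L$, which determines all $i_\fp$. The isometries with a given $M$ form a coset of the automorphism group of $L$. In the definite cases this group is finite. In the indefinite case it is a fixed discrete subgroup of $\mathcal U$, so the sum of $a^{-5/2}$ over the coset is at most $C\int_{\mathcal U}a^{-5/2}$, uniformly in $M$.

We are left with the product over $\fp$ of the sums $\sum_{M_\fp}i_\fp^{-s_\fp+1/4}$, where $M_\fp$ runs through the lattices of $P'_\fp$ isometric to $L_\fp$. We treat planes; for lines there are fewer terms. Let $q$ be the norm of $\fp$.

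By the Cartan decomposition, the number of $M_\fp$ with $i_\fp\leq y$ is $O(y^{1+\epsilon})$ for every $\epsilon>0$. So each local sum converges. For almost all $\fp$, the $M_\fp$ are the self-dual lattices, and $L'_\fp$ is the only one with $i_\fp=1$.
\begin{itemize}
\item If $\fp$ is inert, there are $(q+1)q^{2j-1}$ of them with $i_\fp=q^{2j}$, $j\geq1$. The local sum is $1+O(q^{-3/2})$.
\item If $\fp$ is split, there are $O(jq^j)$ of them with $i_\fp=q^j$, $j\geq1$. The local sum is $1+O(q^{-5/4})$.
\end{itemize}
The product converges. \qed

\end{document}
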